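\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rmk}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\la}{\lambda}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bz}{\mathbf{z}}
\DeclareMathOperator{\Sig}{Sig}

\title{The Edrei--Voiculescu theorem for Macdonald polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the extreme Macdonald--Gibbs measures on infinite Gelfand--Tsetlin patterns. The result holds for all $q,t\in(-1,1)$ and for every sequence of spectral parameters with an accumulation point in $(0,\infty)$. The underlying algebraic statement is a two-sided form of Kerov's conjecture: we find all Laurent series $\Phi$ for which every product $\Phi(z_1)\cdots\Phi(z_N)$ is a nonnegative combination of Macdonald polynomials. For $q=t$ and constant spectral parameters this is the Edrei--Voiculescu description of the characters of $U(\infty)$. The proof conditions the pattern on a long constant row. Above such a row the pattern splits asymptotically into two one-sided patterns, to which Matveev's theorem applies.
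\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Classification of Gibbs measures.}

Let $\Sig_N$ be the set of signatures $\la=(\la_1\ge\dots\ge\la_N)\in\Z^N$, and put $|\la|=\sum_i\la_i$. For $\mu\in\Sig_{N-1}$, write $\mu\prec\la$ if $\la_i\ge\mu_i\ge\la_{i+1}$ for all $i$. An infinite \emph{Gelfand--Tsetlin pattern} is a chain
\[
()=\la^{(0)}\prec\la^{(1)}\prec\la^{(2)}\prec\cdots,\qquad \la^{(i)}\in\Sig_i,
\]
and its \emph{weights} are the integers $w_i=|\la^{(i)}|-|\la^{(i-1)}|$. Characters of $U(\infty)$ correspond to random patterns in which the first $N-1$ rows are uniformly distributed given the $N$th, for every $N$. The extreme ones were determined by Edrei \cite{Edrei} and Voiculescu \cite{Voi}, see also Vershik--Kerov \cite{VK} and Boyer \cite{Boyer}.

The Macdonald processes of Borodin--Corwin \cite{BC} have a deformed version of this property, studied for instance by Borodin--Petrov \cite{BP}. Fix $q,t\in(-1,1)$, and let $\psi_{\la/\mu}>0$ be the branching coefficients of the Macdonald polynomials $P_\la$, recalled in \eqref{eq:psi}.

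\begin{defi}
Let $\ba=(a_1,a_2,\dots)$ be positive reals. A probability measure on infinite patterns is \emph{$\ba$-Gibbs} if there is a function $h\ge0$ on signatures such that for every $N$,
\begin{equation}\label{eq:gibbs}
\Pr(\la^{(1)},\dots,\la^{(N)})=h(\la^{(N)})\prod_{i=1}^N\psi_{\la^{(i)}/\la^{(i-1)}}\,a_i^{w_i}.
\end{equation}
\end{defi}

These measures form a simplex, and the problem is to find its extreme points. Beyond the classical case $q=t$, $a_i\equiv1$, the answer has been found in two directions. Okounkov--Olshanski \cite{OO} treated the Jack limit $q,t\to1$ with $a_i\equiv1$. For $\ba$ a geometric progression of ratio $t^{\pm1}$ there are results of Gorin \cite{Gq}, Cuenca \cite{Cuenca}, Olshanski \cite{Olsh} and Van Peski \cite{VP2}. In all of these cases $P_\la(a_1,\dots,a_N)$ is given by a product formula. For $q\ne t$ and $a_i\equiv1$ it is not, and to our knowledge the problem has remained open there, including for Hall--Littlewood and $q$-Whittaker polynomials. For inhomogeneous $\ba$ the question already arises at $q=t$, see Petrov--Saenz \cite{PS}.

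To state the answer, put $\Pi(u)=(tu;q)_\infty/(u;q)_\infty$. A \emph{Thoma triple} $\rho=(\alpha,\beta,\gamma)$ consists of summable sequences $\alpha_1\ge\alpha_2\ge\dots\ge0$ and $\beta_1\ge\beta_2\ge\dots\ge0$ and a number $\gamma\ge0$. Set
\[
\Pi_\rho(z)=e^{\gamma z}\prod_j\Pi(\alpha_jz)\prod_j(1+\beta_jz).
\]
For $\omega=(d,\rho^+,\rho^-)$, with $d\in\Z$ and $\rho^\pm$ Thoma triples, set
\[
\Phi_\omega(z)=z^d\,\Pi_{\rho^+}(z)\,\Pi_{\rho^-}(z^{-1}).
\]
Let $\Omega(\ba)$ be the set of those $\omega$ for which
\[
\alpha_1^+a_i<1\ \text{ and }\ \alpha_1^-<a_i\ \text{ for all }i,\qquad \beta_1^+a_1\le1,\qquad \beta_1^-<a_1 .
\]
The conditions on $\alpha^\pm$ say that $\Phi_\omega$ converges at every $a_i$. Those on $\beta^\pm$ only remove a redundancy in the parameters.

\begin{thm}\label{thm:gibbs}
Let $q,t\in(-1,1)$, and suppose that some subsequence of $\ba$ converges to a point of $(0,\infty)$. For each $\omega\in\Omega(\ba)$ there is a unique $\ba$-Gibbs measure $M_\omega$ under which the weights are independent with
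\[
\E\,z^{w_i}=\frac{\Phi_\omega(a_iz)}{\Phi_\omega(a_i)},\qquad |z|=1.
\]
The map $\omega\mapsto M_\omega$ is a bijection from $\Omega(\ba)$ onto the set of extreme $\ba$-Gibbs measures.
\end{thm}

\begin{rmk}
The hypothesis covers constant and periodic sequences, and all sequences bounded away from $0$ and $\infty$. It cannot be dropped. If $\sum_ia_i<\infty$, consider the random pattern with nonnegative entries that has a single nonzero weight, equal to $1$, whose position is $i$ with probability proportional to $a_i$. Its law is an extreme $\ba$-Gibbs measure, and its weights are not independent.
\end{rmk}

\subsection{Positive Laurent series and Kerov's conjecture.}

\begin{defi}
Let $\Phi(z)=\sum_{x\in\Z}\varphi_xz^x$ be a nonzero series with $\varphi_x\ge0$ which converges at some positive real number. We call $\Phi$ \emph{Macdonald-positive} if for every $N$ there are $c_\la\ge0$ with
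\begin{equation}\label{eq:pos}
\Phi(z_1)\cdots\Phi(z_N)=\sum_{\la\in\Sig_N}c_\la P_\la(z_1,\dots,z_N).
\end{equation}
\end{defi}

For $q=t$ the $c_\la$ are the minors $\det(\varphi_{\la_i-i+j})$, so this is total positivity of a doubly infinite sequence. For \emph{power} series, the classification at $q=t$ is that of Aissen--Edrei--Schoenberg--Whitney \cite{AESW} and Thoma. For general $q,t$ it was conjectured by Kerov \cite{Kerov} and proved by Matveev \cite{Mat}. The corresponding measures on partitions are studied by Bufetov--Petrov \cite{BuP} and Gorin \cite{G26}. Our second result is the two-sided statement.

\begin{thm}\label{thm:positive}
Let $q,t\in(-1,1)$. A series $\Phi$ is Macdonald-positive if and only if it is a positive multiple of $\Phi_\omega$ for some $\omega=(d,\rho^+,\rho^-)$ with $\alpha_1^+\alpha_1^-<1$.
\end{thm}

The difficulty is to show that $\Phi$ factors at all. We do not know in advance that it has finitely many zeros in any region, or that its factors would inherit positivity. The determinantal identities of the case $q=t$ are not available. Nor can we use nonnegativity of the Macdonald structure constants, which is conjectural for $q,t\ge0$ and is false in part of our range (Remark \ref{rmk:LR}).

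\subsection{Asymptotic factorization.}

Our starting point is an idea of Van Peski \cite{VP}, who used it to derive the laws of corners of $p$-adic random matrices from the laws of products. When groups of parts of a signature move far apart, the Gelfand--Tsetlin patterns below it break into smaller constituent patterns. The branching coefficients then factor, because the terms linking different constituents carry high powers of $q$. We use that result directly in Lemma \ref{lem:large}.

We also need a counterpart in which the constituents are separated by \emph{many equal parts} instead of a large gap, so that the linking terms carry high powers of $t$. Write $j[n]=(j,\dots,j)\in\Sig_n$ and $-\nu=(-\nu_k,\dots,-\nu_1)$, and let $\Sig_k^+$ denote the signatures with nonnegative parts. For a finite chain $T$ of interlacing signatures, let $\psi(T)$ be the product of its branching coefficients.

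\begin{thm}\label{thm:factor}
Let $n\ge k\ge1$. Chains $T=(0[n]\prec\la^{(n+1)}\prec\dots\prec\la^{(n+k)})$ are in bijection with pairs of patterns $T^+=(\kappa^{(1)}\prec\dots\prec\kappa^{(k)})$ and $T^-=(\nu^{(1)}\prec\dots\prec\nu^{(k)})$ with $\kappa^{(i)},\nu^{(i)}\in\Sig_i^+$, via
\[
\la^{(n+i)}=(\kappa^{(i)},0[n-i],-\nu^{(i)}).
\]
There is a constant $C$, depending only on $q$ and $t$, such that for all such $T$,
\[
\left|\log\frac{\psi(T)}{\psi(T^+)\psi(T^-)}\right|\le Ck^3|t|^{n-k}.
\]
\end{thm}

This suggests how to prove Theorem \ref{thm:positive}. The coefficients $c_\la$ define a Markov chain on signatures whose weights are iid with generating function proportional to $\Phi$, whatever the initial state. Started from $0[n]$ with $n$ large, it splits into two one-sided chains, and this should split $\Phi$. However, both halves could escape to infinity while their difference stays bounded. To exclude this we show that for some $j$ the coefficients $c_{j[n]}$ do not decay faster than exponentially. That bound comes from Parseval's identity and Jensen's inequality, as in the easy half of Szeg\H{o}'s theorem on Toeplitz determinants.

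\subsection{Plan of paper.}

Section \ref{sec:prelim} collects the facts we use about Macdonald polynomials and Gibbs measures. In Section \ref{sec:main} we deduce Theorem \ref{thm:gibbs} from Theorem \ref{thm:positive} and an independence statement, Proposition \ref{prop:product}. Section \ref{sec:asym} contains the two asymptotic factorizations. We prove Proposition \ref{prop:product} in Section \ref{sec:indep} and Theorem \ref{thm:positive} in Section \ref{sec:split}.

\section{Symmetric functions preliminaries}\label{sec:prelim}

Throughout, $q,t\in(-1,1)$ are fixed and $0^0=1$. The identities quoted from \cite{Mac} hold on this whole range by analyticity.

\subsection{Macdonald polynomials.}

Let $f(u)=(tu;q)_\infty/(qu;q)_\infty$. This function is smooth and positive on $[-1,1]$ and $f(0)=1$, so
\begin{equation}\label{eq:f}
|\log f(u)|\le C|u|\qquad(|u|\le1).
\end{equation}
For $\mu\prec\la\in\Sig_N$ put
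\begin{equation}\label{eq:psi}
\psi_{\la/\mu}=\prod_{1\le r\le s\le N-1}F_{rs},\qquad
F_{rs}=\frac{f(q^{\mu_r-\mu_s}t^{s-r})\,f(q^{\la_r-\la_{s+1}}t^{s-r})}{f(q^{\la_r-\mu_s}t^{s-r})\,f(q^{\mu_r-\la_{s+1}}t^{s-r})}.
\end{equation}
The Macdonald Laurent polynomials are the symmetric functions given by $P_{()}=1$ and
\begin{equation}\label{eq:branch}
P_\la(z_1,\dots,z_N)=\sum_{\mu\prec\la}\psi_{\la/\mu}\,z_N^{|\la|-|\mu|}P_\mu(z_1,\dots,z_{N-1}),
\end{equation}
see \cite[VI.6 Ex.~2, VI.7]{Mac} and \cite[\S2]{VP}. The following are immediate from \eqref{eq:psi}.
\begin{itemize}
\item $F_{rs}=1$ if $\la_r=\mu_r$ or $\mu_s=\la_{s+1}$. In particular $\psi_{\la/\mu}=1$ if $\mu$ is obtained from $\la$ by deleting its first or its last part.
\item For fixed $N$, the $\psi_{\la/\mu}$ lie in a compact subset of $(0,\infty)$.
\item $\psi_{-\la/-\mu}=\psi_{\la/\mu}$, so that $P_{-\la}(\bz)=P_\la(\bz^{-1})$. Also $P_{\la+1[N]}=z_1\cdots z_NP_\la$.
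\end{itemize}

Define $g_r$ by $\prod_i\Pi(uz_i)=\sum_rg_r(\bz)u^r$, and let $e_r$ be the elementary symmetric polynomials. By the Pieri rules \cite[VI (6.24)]{Mac}, $g_rP_\mu$ and $e_rP_\mu$ are nonnegative combinations of the $P_\la$.

The $P_\la$, $\la\in\Sig_N$, are a basis of the symmetric Laurent polynomials. They are orthogonal for
\[
\langle F,G\rangle=\frac1{N!}\int_{\mathbb T^N}F\,\overline G\,\prod_{i<j}|\Pi(z_i/z_j)|^{-2}\,d\bz ,
\]
where $d\bz$ is the Haar probability measure on the torus. Their norms are
\[
\langle P_\la,P_\la\rangle=\prod_{i<j}\frac{f(q^{\la_i-\la_j}t^{j-i-1})}{f(q^{\la_i-\la_j}t^{j-i})},
\]
see \cite[VI (9.5), VI.9 Ex.~1(d)]{Mac}. By \eqref{eq:f}, there is $C_0$ depending only on $q,t$ with
\begin{equation}\label{eq:norm}
C_0^{-N}\le\langle P_\la,P_\la\rangle\le C_0^N\qquad\text{for all }\la\in\Sig_N.
\end{equation}

\begin{lemma}\label{lem:unique}
Let $h\ge0$ be a function on $\Sig_N$ with $\sum_\la h(\la)P_\la(a_1,\dots,a_N)<\infty$ for some $a_i>0$. Then the series $\sum_\la h(\la)P_\la(\bz)$ determines $h$.
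\end{lemma}
\begin{proof}
Let $g$ be the geometric mean of the $a_i$. Since $P_\la$ is symmetric with nonnegative coefficients, the AM--GM inequality gives $P_\la(g,\dots,g)\le P_\la(a_1,\dots,a_N)$. So the series converges uniformly on the torus of radius $g$, and orthogonality recovers $h$.
\end{proof}

\subsection{Macdonald-positive series.}

We use Matveev's theorem in the following form. It is equivalent to the classification of homomorphisms that are nonnegative on Macdonald symmetric functions, by the Cauchy identity \cite[VI (4.13)]{Mac}.

\begin{thm}[Matveev \cite{Mat}]\label{thm:matveev}
Let $q,t\in(-1,1)$, and let $F$ be a real power series with $F(0)=1$. Suppose that for every $N$ the product $F(z_1)\cdots F(z_N)$ is a nonnegative combination of the $P_\la$, $\la\in\Sig_N^+$. Then $F=\Pi_\rho$ for a Thoma triple $\rho$.
\end{thm}

The Taylor coefficients $(t;q)_r/(q;q)_r$ of $\Pi$ lie in a compact subset of $(0,\infty)$. Hence the series $\Phi_\omega$ has nonnegative coefficients, and it converges at $a>0$ exactly when $\alpha_1^+a<1$ and $\alpha_1^-<a$. Macdonald-positivity is preserved by $\Phi(z)\mapsto Cz^d\Phi(az^{\pm1})$ for $C,a>0$ and $d\in\Z$.

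\begin{lemma}\label{lem:if}
If $\alpha_1^+\alpha_1^-<1$, then $\Phi_\omega$ is Macdonald-positive.
\end{lemma}
\begin{proof}
After rescaling $z$ we may assume $\alpha_1^\pm<1$. By the Pieri rules, a finite product of factors $z^{\pm1}$, $\Pi(\alpha z^{\pm1})$ and $1+\beta z^{\pm1}$ with $0\le\alpha<1$, $\beta\ge0$ is Macdonald-positive. Since $(1+\gamma z/n)^n\to e^{\gamma z}$, the function $\Phi_\omega$ is a uniform limit of such products on the unit circle. Therefore
\[
c_\la:=\Big\langle\prod_i\Phi_\omega(z_i),P_\la\Big\rangle\Big/\langle P_\la,P_\la\rangle\ge0,
\]
and Fatou's lemma gives $\sum_\la c_\la P_\la(1,\dots,1)\le\Phi_\omega(1)^N$. Thus $\sum_\la c_\la P_\la$ converges uniformly on the torus. Its difference from $\prod_i\Phi_\omega(z_i)$ is continuous, symmetric and orthogonal to every $P_\la$, so it vanishes.
\end{proof}

Let $\Phi$ be Macdonald-positive, with coefficients $c_\la$ as in \eqref{eq:pos} and $c_{()}=1$. Inserting \eqref{eq:branch} into \eqref{eq:pos} and using Lemma \ref{lem:unique}, we get
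\begin{equation}\label{eq:eigen}
\sum_{\la\succ\mu,\ |\la|-|\mu|=x}\psi_{\la/\mu}\,c_\la=\varphi_x\,c_\mu\qquad\text{for all $\mu$ and all $x\in\Z$}.
\end{equation}

\subsection{Gibbs measures.}

To an $\ba$-Gibbs measure we attach the symmetric series $G_N(\bz)=\sum_{\la\in\Sig_N}h(\la)P_\la(\bz)$. By \eqref{eq:gibbs} and \eqref{eq:branch},
\begin{equation}\label{eq:gf}
\E\prod_{i=1}^Nz_i^{w_i}=G_N(a_1z_1,\dots,a_Nz_N),\qquad G_N(z_1,\dots,z_{N-1},a_N)=G_{N-1}(z_1,\dots,z_{N-1}).
\end{equation}
By Lemma \ref{lem:unique}, a Gibbs measure is determined by the law of its weights. Conversely, suppose that $G_0=1$, that each $G_N$ is a nonnegative combination of the $P_\la$, and that the second identity in \eqref{eq:gf} holds. Then Lemma \ref{lem:unique} shows that the laws \eqref{eq:gibbs} are consistent, so the $G_N$ come from an $\ba$-Gibbs measure.

We also use two general facts \cite{Dynkin}, \cite[Ch.~7]{Georgii}. An extreme Gibbs measure is trivial on the tail $\sigma$-field $\bigcap_N\sigma(\la^{(n)}:n\ge N)$. Every Gibbs measure is a mixture of extreme ones.

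\begin{rmk}\label{rmk:LR}
A conjecture of Matveev, as recalled in \cite[\S3]{VP}, asserts that the structure constants of the $P_\la$ are nonnegative for $q,t\in[0,1)$ and for $q,t\in(-1,0]$. The second half is false. Take $q=0$, $N=4$ and $\delta=(3,2,1,0)$. Then $P_{(2,2,0,0)}=s_{22}-ts_{211}+t^3s_{1111}$. At $t=-1$, the symmetrization formula for Hall--Littlewood polynomials gives $P_{\kappa+\delta}=s_\kappa\prod_{i<j}(z_i+z_j)$. Hence at $t=-1$,
\[
P_\delta\,P_{(2,2,0,0)}=P_{(5,4,1,0)}+P_{(5,3,2,0)}-P_{(4,3,2,1)}.
\]
These structure constants are polynomials in $t$, so the last one is negative for $t$ near $-1$. Our proofs use only the Pieri rules.
\end{rmk}

\section{Extreme Gibbs measures}\label{sec:main}

The following statement is proved in Section \ref{sec:indep}.

\begin{prop}\label{prop:product}
Suppose that a subsequence of $\ba$ converges to a point of $(0,\infty)$. Then for each extreme $\ba$-Gibbs measure there is a Macdonald-positive series $\Phi$, convergent at every $a_i$, such that
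\begin{equation}\label{eq:prod}
G_N(\bz)=\prod_{i=1}^N\frac{\Phi(z_i)}{\Phi(a_i)}\qquad\text{for all }N.
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:gibbs}, conditional on Proposition \ref{prop:product} and Theorem \ref{thm:positive}]
Dividing all $a_i$ by $a_1$ does not change the set of Gibbs measures, so assume $a_1=1$. For $\omega\in\Omega(\ba)$, Lemma \ref{lem:if} shows that \eqref{eq:prod} with $\Phi=\Phi_\omega$ defines a Gibbs measure $M_\omega$. Its weights have the stated law by \eqref{eq:gf}, and that law determines it.

\emph{Every extreme measure is some $M_\omega$.} By Proposition \ref{prop:product} and Theorem \ref{thm:positive}, it is given by \eqref{eq:prod} with $\Phi=\Phi_\omega$, and convergence at the $a_i$ gives the conditions on $\alpha^\pm$. Only finitely many $j$ have $\beta_j^+>1$ or $\beta_j^-\ge1$. The identity $1+\beta z=\beta z(1+\beta^{-1}z^{-1})$ moves each of these factors to the other side, after which $\omega\in\Omega(\ba)$.

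\emph{The map is injective.} The measure $M_\omega$ determines $\Phi_\omega$ up to a scalar. The function $\Pi_{\rho^+}(z)$ is holomorphic and zero-free for $|z|<1$. For some $\epsilon>0$, the same holds for $\Pi_{\rho^-}(z^{-1})$ on $|z|>1-\epsilon$, including $\infty$. So $d$ is the winding number of $\Phi_\omega$ on circles of radius slightly less than $1$, and the Laurent expansion of $\log(z^{-d}\Phi_\omega)$ there determines $\Pi_{\rho^\pm}$. Finally, $\Pi_\rho$ determines $\rho$. Indeed, $1/\alpha_1$ is its radius of convergence, and dividing by $\Pi(\alpha_1z)$ and repeating gives all the $\alpha_j$. Once these factors are removed, the zeros give the $\beta_j$, and what remains gives $\gamma$.

\emph{Every $M_\omega$ is extreme.} Write $M_\omega$ as a mixture of extreme measures, given by \eqref{eq:prod} with a random series $\Phi'=\sum_x\varphi'_xz^x$. Normalize $\Phi'$ and $\Phi_\omega=\sum_x\varphi_xz^x$ so that their values at $a_1$ and $a_2$ have product $1$. Comparing $G_2$ gives $\E[\varphi'_x\varphi'_y]=\varphi_x\varphi_y$ for all $x,y$. Hence $\E[(\varphi'_x\varphi_y-\varphi'_y\varphi_x)^2]=0$, so $\Phi'$ is almost surely proportional to $\Phi_\omega$. Thus almost every extreme component equals $M_\omega$.
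\end{proof}

\section{Asymptotics of Macdonald polynomials}\label{sec:asym}

\subsection{A long block of equal parts.}

\begin{proof}[Proof of Theorem \ref{thm:factor}]
Iterated interlacing with $0[n]$ gives $\la^{(n+i)}_r\ge0$ for $r\le n$ and $\la^{(n+i)}_r\le0$ for $r>i$. So $\la^{(n+i)}$ has the stated form. The remaining interlacing conditions say exactly that $T^+$ and $T^-$ are patterns.

Fix $i\le k$ and let $\la=\la^{(n+i)}$, $\mu=\la^{(n+i-1)}$, with $\la^{(n)}=0[n]$. Then $\la_r=\mu_r=0$ for $i<r\le n$, and $\mu_s=\la_{s+1}=0$ for $i\le s<n$. Hence $F_{rs}=1$ in \eqref{eq:psi} unless one of the following holds:
\[
\text{(A)}\ \ r\le s\le i-1;\qquad
\text{(B)}\ \ n+1\le r\le s;\qquad
\text{(C)}\ \ r\le i\text{ and }s\ge n.
\]
The factors of type (A) multiply to $\psi_{\kappa^{(i)}/\kappa^{(i-1)}}$. Those of type (B) multiply to $\psi_{-\nu^{(i)}/-\nu^{(i-1)}}=\psi_{\nu^{(i)}/\nu^{(i-1)}}$. There are $i^2$ factors of type (C). Each has $s-r\ge n-k$, and all exponents of $q$ in it are nonnegative. So $|\log F_{rs}|\le4C|t|^{n-k}$ by \eqref{eq:f}. Summing over $i$ finishes the proof.
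\end{proof}

\subsection{A large first part.}

The following is a special case of the asymptotic factorization theorem of \cite[\S1.3]{VP}. For fixed $\kappa\in\Sig_N$, as $L\to\infty$,
\begin{equation}\label{eq:VP}
y^{-L}P_{(L,\kappa)}(z_1,\dots,z_N,y)\longrightarrow P_\kappa(\bz)\prod_{i=1}^N\Pi(z_i/y)
\end{equation}
in the sense that the coefficient of each monomial converges. We need a version with control on the tails.

Fix $a_1,\dots,a_N>0$ and numbers $a_*>b_0>\max_ia_i$. In this subsection and in the proof of Lemma \ref{lem:remove}, $P_\mu(\ba)$ and $P_\mu(\ba\bz)$ denote values at $(a_1,\dots,a_N)$ and $(a_1z_1,\dots,a_Nz_N)$. For $\la=(L,\kappa)\in\Sig_{N+1}$ and $b>0$, consider the probability measure
\[
K_{\la,b}(\mu)=\frac{\psi_{\la/\mu}\,b^{|\la|-|\mu|}P_\mu(\ba)}{P_\la(\ba,b)},\qquad\mu\prec\la .
\]
On its support, $\mu_i\ge\kappa_i$ for all $i$.

\begin{lemma}\label{lem:large}
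\begin{enumerate}
\item The laws of $|\mu|-|\kappa|$ under $K_{\la,b}$, for $\la\in\Sig_{N+1}$ and $b\ge b_0$, form a tight family.
\item For fixed $\kappa$ and $\bz\in\mathbb T^N$, as $L\to\infty$ and $b\to a_*$,
\[
\frac{P_\la(\ba\bz,b)}{P_\la(\ba,b)}\longrightarrow\frac{P_\kappa(\ba\bz)}{P_\kappa(\ba)}\prod_{i=1}^N\frac{\Pi(a_iz_i/a_*)}{\Pi(a_i/a_*)}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:branch}, $P_\la(\bz,b)=b^L\sum_{r\ge0}b^{-r}A_r(\bz)$, where
\[
A_r=\sum_{\mu\prec\la,\ |\mu|=|\kappa|+r}\psi_{\la/\mu}P_\mu,\qquad A_0=P_\kappa.
\]
The branching coefficients are bounded above and below, so $P_\mu(\ba)$ is comparable to the Schur polynomial $s_\mu(\ba)$, with constants depending only on $N,q,t$. The Pieri rule for Schur polynomials then gives
\[
A_r(\ba)\le B\,s_{(r)}(\ba)\,P_\kappa(\ba),\qquad B=B(N,q,t).
\]
Thus $K_{\la,b}(|\mu|-|\kappa|=r)\le Bb_0^{-r}s_{(r)}(\ba)$. This is summable in $r$, which proves (1). By \eqref{eq:VP}, $A_r\to g_rP_\kappa$ as $L\to\infty$. Since $|A_r(\ba\bz)|\le A_r(\ba)$, dominated convergence gives (2).
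\end{proof}

\section{Independence of the weights}\label{sec:indep}

In this section we prove Proposition \ref{prop:product}. Fix an infinite set $I$ of indices along which $a_n\to a_*\in(0,\infty)$. All limits in $n$ are taken along $I$.

Since $G_N$ is symmetric, \eqref{eq:gf} shows that every $\ba$-Gibbs measure satisfies
\begin{equation}\label{eq:swap}
\Pr(A,\ w_i=x,\ w_j=y)=(a_i/a_j)^{x-y}\Pr(A,\ w_i=y,\ w_j=x)
\end{equation}
for any event $A$ specifying finitely many other weights. Call the measure \emph{escaping} if $\Pr(w_n=x)\to0$ for every $x\in\Z$. The next lemma is a weighted form of the usual proof of de Finetti's theorem.

\begin{lemma}\label{lem:definetti}
An extreme $\ba$-Gibbs measure which is not escaping has the form \eqref{eq:prod}.
\end{lemma}
\begin{proof}
Pass to a subsequence along which $\Pr(w_n=x)\to p(x)$ for all $x$, with $p\not\equiv0$. Put $\varphi_x=p(x)a_*^{-x}$ and $\Phi=\sum_x\varphi_xz^x$. Write $\Pr(x_1,\dots,x_N)$ for the law of the first $N$ weights. Tail triviality and reverse martingale convergence give
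\[
\Pr(w_1=x_1,\dots,w_N=x_N,\ w_n=y)\to\Pr(x_1,\dots,x_N)\,p(y).
\]
Apply \eqref{eq:swap} to the indices $N$ and $n$, and let $n\to\infty$. This yields
\[
\Pr(x_1,\dots,x_N)\,\varphi_y\,a_N^y=\Pr(x_1,\dots,x_{N-1},y)\,\varphi_{x_N}a_N^{x_N}.
\]
Summing over $y$ shows that $\Phi(a_N)<\infty$ and that
\[
\Pr(x_1,\dots,x_N)=\Pr(x_1,\dots,x_{N-1})\,\varphi_{x_N}a_N^{x_N}/\Phi(a_N).
\]
Induction on $N$ gives \eqref{eq:prod}. Then $\Phi$ is Macdonald-positive by the definition of $G_N$.
\end{proof}

\begin{lemma}\label{lem:direction}
For an escaping measure, either $a_j<a_*$ for all $j$ and $w_n\to+\infty$ in probability, or $a_j>a_*$ for all $j$ and $w_n\to-\infty$ in probability.
\end{lemma}
\begin{proof}
If $a_n\le a_j$, then \eqref{eq:swap} gives $\Pr(w_n>X\ge w_j)\le\Pr(w_j>X\ge w_n)$, and hence $\Pr(w_n>X)\le\Pr(w_j>X)$.

Suppose some term of $\ba$ is at least $a_*$. Then there is $j$ with $a_n\le a_j$ for all large $n\in I$: take a term larger than $a_*$ if there is one, and otherwise a term equal to $a_*$. So $w_n$ is bounded above in probability. In the same way, if some term is at most $a_*$, then $w_n$ is bounded below in probability. For an escaping measure these cannot both hold, and the lemma follows.
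\end{proof}

An escaping measure has a pole at $a_*$, which we now remove. Removal of poles is also a step in the one-sided theory \cite{AESW,Mat}.

\begin{lemma}\label{lem:remove}
Suppose that $a_j<a_*$ for all $j$, and let $M$ be an escaping $\ba$-Gibbs measure. Then there is an $\ba$-Gibbs measure $M'$ with
\begin{equation}\label{eq:remove}
G_N(\bz)=G'_N(\bz)\prod_{i=1}^N\frac{\Pi(z_i/a_*)}{\Pi(a_i/a_*)}\qquad\text{for all }N.
\end{equation}
If $M$ is extreme, so is $M'$.
\end{lemma}
\begin{proof}
Fix $N$ and let $n>N$. By symmetry and \eqref{eq:branch},
\[
G_n(z_1,\dots,z_N,a_{N+1},\dots,a_{n-1},y)=\sum_{\la\in\Sig_{N+1}}h_n(\la)P_\la(\bz,y)\qquad\text{with }h_n\ge0.
\]
Sample $\la=(L,\kappa)$ with probability $h_n(\la)P_\la(\ba,a_n)$, and then sample $\mu$ from $K_{\la,a_n}$. Setting $y=a_n$ above and using Lemma \ref{lem:unique}, we see that $\mu$ has the law of $\la^{(N)}$. Setting $z_i=a_i$, we see that $|\la|-|\mu|$ has the law of $w_n$.

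Since $L\ge|\la|-|\mu|$, Lemma \ref{lem:direction} gives $L\to\infty$ in probability. The law of $\mu$ does not depend on $n$, so Lemma \ref{lem:large}(1) shows that $\kappa$ is tight. Pass to a subsequence along which its law converges to $\pi_N$. For $\bz\in\mathbb T^N$, Lemma \ref{lem:large}(2) gives
\[
G_N(\ba\bz)=\E\,\frac{P_\la(\ba\bz,a_n)}{P_\la(\ba,a_n)}\longrightarrow\sum_\kappa\pi_N(\kappa)\frac{P_\kappa(\ba\bz)}{P_\kappa(\ba)}\prod_{i=1}^N\frac{\Pi(a_iz_i/a_*)}{\Pi(a_i/a_*)}.
\]
This is \eqref{eq:remove}, with $G'_N$ a nonnegative combination of the $P_\kappa$. As $\Pi$ has no zeros in the unit disc, the $G'_N$ are uniquely determined and inherit the consistency relation in \eqref{eq:gf}. So they define a Gibbs measure $M'$.

By the Pieri rule, \eqref{eq:remove} defines an affine map $M'\mapsto M$ from the set of $\ba$-Gibbs measures to itself, and this map is injective. Hence $M'$ is extreme if $M$ is.
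\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:product}]
By Lemma \ref{lem:definetti} we may assume that the measure is escaping. The map $\la\mapsto-\la$ exchanges $\ba$ and $\ba^{-1}$, so by Lemma \ref{lem:direction} we may also assume $a_j<a_*$ for all $j$. Apply Lemma \ref{lem:remove} repeatedly, for as long as the resulting measure is escaping.

After $r$ steps, \eqref{eq:remove} exhibits $w_1$ as the sum of $r$ iid nonconstant variables and one further independent variable. The largest atom of such a sum tends to $0$ as $r\to\infty$, so the procedure stops at some finite $r$. The measure reached has the form \eqref{eq:prod} with some series $\Phi'$, by Lemma \ref{lem:definetti}. The original measure then has this form with $\Phi(z)=\Phi'(z)\Pi(z/a_*)^r$.
\end{proof}

\section{Splitting a positive Laurent series}\label{sec:split}

Let $\Phi=\sum_x\varphi_xz^x$ be Macdonald-positive, with coefficients $c_\la$. After rescaling we may assume $\Phi(1)=1$, so that $\varphi$ is a probability measure on $\Z$. Constants in this section may depend on $\Phi$.

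If $\mu$ is obtained from $\la$ by deleting a first or last part $x$, then $\psi_{\la/\mu}=1$, and \eqref{eq:eigen} gives $c_\la\le\varphi_xc_\mu$. Iterating,
\begin{equation}\label{eq:block}
c_\la\le\prod_i\varphi_{\la_i},\qquad\text{and}\qquad c_\la\le c_\mu\ \text{ whenever $\mu$ is a block of consecutive parts of $\la$.}
\end{equation}

\subsection{Constant rows are not too unlikely.}

\begin{lemma}\label{lem:tails}
There are $C,\epsilon>0$ with $\varphi_x\le Ce^{-\epsilon|x|}$ for all $x$.
\end{lemma}
\begin{proof}
Multiplying by a power of $z$, we may assume $\varphi_0>0$. The case $N=2$ of \eqref{eq:pos} reads
\[
\varphi_x\varphi_y=\sum_{r+s=x+y,\ s\le x\le r}c_{(r,s)}\,\psi_{(r,s)/(x)},
\]
and these branching coefficients lie in an interval $[B^{-1},B]$. Let $x,y\ge0$. Every pair $(r,s)$ occurring in the sum for $\varphi_{x+y}\varphi_0$ also occurs in the sum for $\varphi_x\varphi_y$. So $\varphi_{x+y}\varphi_0\le B^2\varphi_x\varphi_y$.

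Choose $y\ge1$ with $B^2\varphi_y\le\varphi_0/2$. Then $\varphi_{x+y}\le\varphi_x/2$ for all $x\ge0$. The argument for $x\le0$ is symmetric.
\end{proof}

\begin{prop}\label{prop:flat}
There is $j\in\Z$ such that $c_{j[n]}>0$ for all $n$ and
\[
\limsup_{n\to\infty}\ c_{j[n+1]}/c_{j[n]}>0.
\]
\end{prop}
\begin{proof}
By Lemma \ref{lem:tails}, $\Phi$ is holomorphic near the unit circle. Hence $J=\int_{\mathbb T}\log|\Phi|$ is finite.

Normalize the measure defining $\langle\cdot,\cdot\rangle$ on $\mathbb T^N$ to have mass $1$. It is invariant under simultaneous rotation of the coordinates, so each $z_i$ is uniformly distributed. The series \eqref{eq:pos} converges uniformly on the torus. Orthogonality and Jensen's inequality therefore give
\[
\sum_{\la\in\Sig_N}c_\la^2\,\langle P_\la,P_\la\rangle=\Big\langle\prod_i\Phi(z_i),\prod_i\Phi(z_i)\Big\rangle\ge\langle1,1\rangle\,e^{2NJ}.
\]
By \eqref{eq:norm}, there is a constant $C_1>1$ with $\sum_\la c_\la^2\ge C_1^{-N}$. On the other hand,
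\[
\sum_\la c_\la\le\sum_\la c_\la P_\la(1,\dots,1)=1.
\]
So for each $N$ there is $\la\in\Sig_N$ with $c_\la\ge C_1^{-N}$.

For this $\la$, Lemma \ref{lem:tails} and \eqref{eq:block} give $\sum_i|\la_i|\le KN$, with an integer $K\ge1$ independent of $N$. At least half of the parts of $\la$ then lie in $[-2K,2K]$. So some $j$ in this interval occurs in $\la$ with multiplicity $n\ge N/(8K+2)$. By \eqref{eq:block},
\[
c_{j[n]}\ge c_\la\ge C_1^{-(8K+2)n}.
\]
One value of $j$ occurs for infinitely many $N$, and for that value $\limsup_nc_{j[n]}^{1/n}>0$. The sequence $c_{j[n]}$ is nonincreasing by \eqref{eq:block}, so all its terms are positive. Finally, the upper limit of the ratios is at least the upper limit of the $n$th roots.
\end{proof}

\subsection{The chain started from a constant row.}

\begin{prop}\label{prop:split}
We have $\Phi(z)=z^j\Phi^+(z)\Phi^-(z^{-1})$, where $j\in\Z$ and $\Phi^\pm$ are Macdonald-positive power series with $\Phi^\pm(1)=1$.
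\end{prop}
\begin{proof}
Replacing $\Phi$ by $z^{-j}\Phi$, we may assume that Proposition \ref{prop:flat} holds with $j=0$. By \eqref{eq:eigen}, the numbers $\psi_{\la/\mu}c_\la/c_\mu$ are transition probabilities $\mu\to\la$ on the set of signatures with $c_\mu>0$. Moreover, from any initial state, the successive increments $w_1,w_2,\dots$ of $|\la|$ are iid with law $\varphi$.

Let $\Pr_n$ be the law of this chain started from $0[n]$. For $k\le n$, encode its first $k$ steps by a pair $(T^+,T^-)$ as in Theorem \ref{thm:factor}. Let $u_i\ge0$ and $v_i\ge0$ be the weights of $T^+$ and $T^-$, so that $w_i=u_i-v_i$. If $\kappa$ and $\nu$ are their top rows, Theorem \ref{thm:factor} gives
\begin{equation}\label{eq:approx}
\Pr\nolimits_n(T^+,T^-)=(1+o(1))\,\psi(T^+)\,\psi(T^-)\,\frac{c_{(\kappa,0[n-k],-\nu)}}{c_{0[n]}}.
\end{equation}
For fixed $k$, the error is uniform in $(T^+,T^-)$ as $n\to\infty$. The polynomials $P_\kappa$ and $P_\nu$ are symmetric. So, up to a uniform factor $1+o(1)$, the joint law of $(u_1,\dots,u_k)$ and $(v_1,\dots,v_k)$ is invariant under permuting the two vectors \emph{separately}.

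\emph{Step 1: a limit with positive mass.} Choose $\delta>0$ and a sequence of $n$ along which $c_{0[n+1]}/c_{0[n]}\ge\delta$. Refine it so that $\Pr_n(T^+,T^-)$ has a limit $\pi(T^+,T^-)$ for every $k\ge1$ and every pair of patterns with $k$ rows. By \eqref{eq:approx},
\begin{equation}\label{eq:limit}
\pi(T^+,T^-)=\psi(T^+)\,\psi(T^-)\,C(\kappa,\nu)
\end{equation}
for some function $C\ge0$. Let $\eta$ be the total mass of $\pi$ on pairs with one row. Since $\Pr_n(u_1=v_1=0)=c_{0[n+1]}/c_{0[n]}$, we have $\delta\le\eta\le1$.

\emph{Step 2: no further mass is lost.} Fix a pair $(T^+,T^-)$ with $k\ge1$ rows, and let $y$ be its value of $v_1$. Exchanging $u_1$ and $u_{k+1}$, we find
\begin{align*}
\Pr\nolimits_n(T^+,T^-,\ u_{k+1}>X)&\le\Pr\nolimits_n(v_1=y,\ u_{k+1}>X)\\
&\le(1+o(1))\Pr\nolimits_n(v_1=y,\ u_1>X)\le(1+o(1))\sum_{x>X-y}\varphi_x .
\end{align*}
The same argument applies to $v_{k+1}$. Only finitely many extensions of $(T^+,T^-)$ by one row have $u_{k+1},v_{k+1}\le X$. Hence $\pi(T^+,T^-)$ is the sum of $\pi$ over all extensions by one row. It follows that $\pi/\eta$ defines a probability measure $\mathbb Q$ on pairs of infinite patterns with nonnegative entries.

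\emph{Step 3: the two factors.} By \eqref{eq:limit}, each marginal of $\mathbb Q$ is a Gibbs measure with $a_i\equiv1$. Decompose it into extreme measures and apply Proposition \ref{prop:product} and the law of large numbers. We find that, $\mathbb Q$-almost surely, the empirical distributions of the $u_i$ and of the $v_i$ converge to probability measures $\varphi^+$ and $\varphi^-$ on $\Z_{\ge0}$ whose generating series $\Phi^\pm$ are Macdonald-positive. These limits may be random.

By \eqref{eq:limit}, the sequences $(u_i)$ and $(v_i)$ are separately exchangeable under $\mathbb Q$. Condition on $u_1,\dots,u_k$ and on the multiset $\{v_1,\dots,v_k\}$. Then $\#\{i\le k:u_i=x,\ v_i=y\}$ is hypergeometric, with variance at most $k/4$. Therefore
\begin{equation}\label{eq:joint}
\frac1k\,\#\{i\le k:u_i=x,\ v_i=y\}\longrightarrow\varphi^+_x\varphi^-_y\qquad\text{in probability.}
\end{equation}

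On the other hand, Fatou's lemma gives
\[
\mathbb Q(w_1=x_1,\dots,w_k=x_k)\le\eta^{-1}\varphi_{x_1}\cdots\varphi_{x_k}.
\]
So the law of $(w_i)$ under $\mathbb Q$ is absolutely continuous with respect to that of an iid sequence with law $\varphi$. Its empirical distribution thus converges to $\varphi$ almost surely. Together with \eqref{eq:joint}, this shows that almost surely
\[
\varphi_m\ge\sum_{x-y=m}\varphi_x^+\varphi_y^-\qquad\text{for all }m\in\Z.
\]
Both sides sum to $1$ over $m$, so equality holds. Any typical outcome of $(\Phi^+,\Phi^-)$ gives the required factorization.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
One direction is Lemma \ref{lem:if}. For the other, rescale so that $\Phi(1)=1$ and apply Proposition \ref{prop:split}. Dividing $\Phi^+$ by its lowest-order term gives a Macdonald-positive power series $F$ with $F(0)=1$. By the first inequality in \eqref{eq:block}, applied to $\Phi^+$ with its leading power of $z$ removed, only signatures in $\Sig_N^+$ occur in the expansion of $\prod_iF(z_i)$. So $F=\Pi_{\rho^+}$ by Theorem \ref{thm:matveev}, and $\alpha_1^+<1$ because $F(1)<\infty$. The same applies to $\Phi^-$.

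Hence $\Phi$ is a positive multiple of $\Phi_\omega$ with $\alpha_1^+\alpha_1^-<1$. Undoing the rescaling of $z$ preserves this form and the product $\alpha_1^+\alpha_1^-$.
\end{proof}

The proof of Proposition \ref{prop:product} did not use Theorem \ref{thm:positive}, so this also completes the proof of Theorem \ref{thm:gibbs}.

\end{document}
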